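\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ad}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
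\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\taut}{taut}

\begin{document}
\title{Product loci with small factors are tautological in the cohomology of $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A_g$ be the moduli space of principally polarized abelian varieties. We show that if $g=g_1+\dots+g_\ell$ with $4g_i+2<g$ for all $i$, then every algebraic cycle on $\A_{g_1}\times\dots\times\A_{g_\ell}$ pushes forward to a tautological class in the cohomology of $\A_g$. This answers a question of Canning, Molcho, Oprea and Pandharipande in cohomology for almost all partitions of $g$. We prove the same for loci with real multiplication by a field of degree at least six. We also establish the cohomological form of the socle conjectures of Canning, Oprea and Pandharipande in every genus.
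\end{abstract}
\maketitle

\section{Introduction}

The moduli stack $\A_g$ of complex principally polarized abelian varieties has two evident sources of algebraic classes. One is the Hodge bundle $\E$, whose Chern classes $\lambda_i$ generate the \emph{tautological ring} $R^*(\A_g)$ inside the rational Chow ring. Van der Geer \cite{vdG} determined this ring: it is one-dimensional in codimension $\binom g2$ and zero beyond. We write $RH^*(\A_g)$ for its image in $H^*(\A_g,\qq)$.

The other source is the geometry of the abelian varieties themselves. The simplest loci are the images of the product maps
\[\A_{g_1}\times\dots\times\A_{g_\ell}\to\A_g,\qquad g=g_1+\dots+g_\ell .\]
Canning, Molcho, Oprea and Pandharipande \cite{CMOP} constructed a projection $\taut$ of the Chow ring onto $R^*(\A_g)$, and expressed the projection of each product class as an explicit determinant in the $\lambda_i$. Their formula leaves open whether it computes the class itself.
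\begin{itemize}
\item \textbf{Question} \cite[Question A]{CMOP}: For which partitions does $[\A_{g_1}\times\dots\times\A_{g_\ell}]$ differ from its tautological projection?
\item \textbf{Conjecture} \cite[Conjecture 10]{COP}: The class $[\A_1\times\dots\times\A_1]$ is tautological for all $g$.
\end{itemize}
Both are posed in the Chow ring. In this paper we study them in cohomology. We first recall what is known.
\begin{enumerate}
\item[(a)] (low genus) For $g\le5$, all algebraic classes lie in $RH^*(\A_g)$ \cite[Proposition 7]{COP}. The Conjecture is proved in \cite{COP} for $g\le 4$.
\item[(b)] (low codimension) Algebraic classes of codimension less than $g-1$ lie in $RH^*(\A_g)$, by Ta\"ibi's appendix to \cite{HT}. See \cite{CPT} for further results in low degree.
\item[(c)] (two factors) The class $[\A_1\times\A_5]$ is not tautological, even in cohomology \cite{COP}. In the Chow ring, $[\A_1\times\A_{g-1}]$ is not tautological for $g=12$ and even $g\ge16$ \cite{IL}. See \cite{GGI} for the relation of these cycles to modular forms, and \cite{Ten} for Torelli pullbacks of general products.
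\end{enumerate}

Our main theorem says that the behavior in (c) disappears once all the factors are small, whatever cycle we place on the product.

\begin{thm}\label{main}
Suppose $g=g_1+\dots+g_\ell$ and $4g_i+2<g$ for all $i$. Then the pushforward of every algebraic cycle on $\A_{g_1}\times\dots\times\A_{g_\ell}$ has class in $RH^*(\A_g)$. In particular,
\[[\A_{g_1}\times\dots\times\A_{g_\ell}]=\taut([\A_{g_1}\times\dots\times\A_{g_\ell}])\quad\text{in }H^*(\A_g,\qq).\]
\end{thm}

\begin{rem}
The largest part of a typical partition of $g$ has order $\sqrt g\log g$ \cite{EL}. Thus the proportion of partitions covered by Theorem \ref{main} tends to $1$. The cycles it covers have dimension up to roughly $g^2/8$.
\end{rem}

The proof uses only the tangent spaces of the cycle. It therefore applies equally to loci of abelian varieties that split up to isogeny, and to real multiplication.

\begin{thm}\label{RM}
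Let $F$ be a totally real field of degree at least $5$. If the degree is $5$, assume $g\ne10$. Let $Z\subset\A_g$ be a closed subvariety such that each $A\in Z$ admits an embedding $F\hookrightarrow\End(A)\otimes\qq$ fixed by the Rosati involution. Then $[Z]\in RH^*(\A_g)$.
\end{thm}

In the top codimensions, no hypothesis on the cycle is needed.

\begin{thm}\label{socle}
For every $g$, each algebraic cycle on $\A_g$ of codimension at least $\binom g2$ has class in $RH^*(\A_g)$. In particular,
\[[\A_1\times\dots\times\A_1]=\Big(\prod_{i=1}^g\frac{i}{6|B_{2i}|}\Big)\lambda_1\cdots\lambda_{g-1}\quad\text{in }H^{g(g-1)}(\A_g,\qq),\]
where the $B_{2i}$ are the Bernoulli numbers.
\end{thm}

Theorem \ref{socle} gives the Conjecture in cohomology. It also gives the cohomological form of its extensions to Noether--Lefschetz cycles \cite[Conjecture 12 and Speculation 15]{COP}.

\subsection*{Sketch of the proof}
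The three theorems come from a single criterion, Theorem \ref{criterion}, whose proof has three steps. Like (a) and (b), it relies on Arthur's classification \cite{Ar}.

\smallskip
\textit{(1) The type of a cycle:} Differential forms on $\A_g$ have a decomposition, finer than the Hodge decomposition, indexed by pairs of subsets of $\{1,\dots,g\}$. The class of $Z$ is represented by a square-integrable harmonic form, and the tangent spaces of $Z$ limit the subsets that occur. Refined types have been used to study cycles on Shimura varieties by Clozel--Venkataramana \cite{CV} and Bergeron--Millson--M\oe glin \cite{BMM}, among others.

\smallskip
\textit{(2) Few representations:} We compare these limits with the Vogan--Zuckerman classification. Besides the trivial representation, at most two families of automorphic representations remain. They are attached to elliptic cusp forms of weights $2g$ and $2g-2$.

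\smallskip
\textit{(3) The boundary:} These two families do contain harmonic forms of the permitted types. We prove that the ones which could contribute to $[Z]$ are exact. This is where we use that $\A_g$ is not compact. The argument combines Howe's notion of rank \cite{Ho} with pseudo-Eisenstein forms, which Rohlfs--Speh \cite{RS} used to study residual classes.

\section{Notation and conventions}\label{conventions}

Forms on $\A_g$ are invariant forms on the Siegel space $\mathfrak H_g$. Statements that require a manifold are applied on a cover $\A_g(3)$, equivariantly.

\subsection{Types}
Let $V=\cc^g$ have basis $v_1,\dots,v_g$. For a subset $S=\{s_1>s_2>\dots\}$ of $\{1,\dots,g\}$, we put $s_i=0$ for $i>\#S$, and
\[\sigma_k(S)=s_1+\dots+s_k,\qquad |S|=\sigma_g(S).\]
There is a multiplicity-free decomposition of $\GL(V)$-modules \cite[I.5]{Mac}
\[\wedge^d\Sym^2V=\bigoplus_{|S|=d}V_S .\]
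The Young diagram of $V_S$ has Frobenius coordinates $(s_1,s_2,\dots\,|\,s_1-1,s_2-1,\dots)$, and its highest weight vector is
\begin{equation}\label{vS}
v_S=\bigwedge_i\ \bigwedge_{i\le j<i+s_i}v_iv_j .
\end{equation}
The wedge pairing into the top degree matches $V_S$ with $V_{S^c}$, where $S^c$ is the complement of $S$. By the Littlewood--Richardson rule,
\begin{equation}\label{LR}
\text{the ideal generated by $V_{S_0}$ is a sum of $V_S$ with $\sigma_k(S)\ge\sigma_k(S_0)$ for all $k$.}
\end{equation}
As $\Omega^1_{\A_g}=\Sym^2\E$, we get a decomposition $\Omega^d=\bigoplus_{|S|=d}\E_S$. A form has \emph{type $(S,S')$} if it is a section of $\E_S\otimes\overline{\E_{S'}}$.

\subsection{Harmonic forms}
Let $G=\Sp_{2g}$, $\Gamma=G(\zz)$ and $K=\U(g)$. We write $\cc^{2g}=V\oplus\overline V$, where $v_i$ and $\bar v_i$ span the $i$th standard hyperbolic plane and $v_i+\bar v_i$ is a standard basis vector. The complexified Lie algebra is $\fg=\Sym^2\cc^{2g}=\fk\oplus\fp$, with $\fp=\fp^+\oplus\fp^-$, $\fp^+=\Sym^2V$ and $\fp^-=\Sym^2\overline V$. A $k$-form on $\A_g$ is a $K$-map $\wedge^k\fp\to C^\infty(\Gamma\backslash G(\rr))$.

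Let $\Hh$ be the space of square-integrable harmonic forms. The $L^2$-cohomology of $\A_g$ is finite dimensional and is identified with
\begin{equation}\label{mats}
\Hh^k=\bigoplus_\pi\Hom_K(\wedge^k\fp,\pi_\infty)
\end{equation}
\cite{BC,BW}. Here $\pi$ runs, with multiplicity, over the discrete automorphic representations of $G$ of level one such that $H^*(\fg,K;\pi_\infty)\neq0$. Each summand is a direct sum of its pieces of type $(S,S')$. The trivial representation contributes the invariant forms, which are the polynomials in the Chern forms of $\E$.

Let $\star$ be the conjugate-linear Hodge star. It takes type $(S,S')$ to type $(S^c,S'^c)$. Let $\Hh_c\subset\Hh$ consist of the harmonic projections of closed, compactly supported forms. It is stable under Hecke operators. By Poincar\'e duality, for $\eta\in\Hh$,
\begin{equation}\label{PD}
\star\eta\text{ is exact}\iff\eta\perp\Hh_c .
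\end{equation}
Let $\varrho$ denote the distance to a fixed point of $\A_g$. The next lemma is a standard Agmon-type estimate.

\begin{lem}\label{decay}
There is $\epsilon>0$ such that every closed, compactly supported form can be written $\omega=\eta+d\xi$, where $\eta\in\Hh$ is its harmonic projection and $e^{\epsilon\varrho}\eta$, $e^{\epsilon\varrho}\xi$ are square-integrable.
\end{lem}
\begin{proof}
Since the $L^2$-cohomology is finite dimensional, $d$ has closed range and $D=d+d^*$ is Fredholm. Thus $\omega=\eta+d\xi$ with $\xi\in L^2$ and $d^*\xi=0$. Moreover, there is $\epsilon>0$ with $2\epsilon\|u\|\le\|Du\|$ for all $u$ in the domain of $D$ supported outside some compact set \cite{An}.

Let $\theta$ be a cutoff function that vanishes near this set and equals $1$ outside a larger compact set. Put $w_R=\theta\exp(\epsilon\min(\varrho,R))$. If $u,Du\in L^2$, then
\[2\epsilon\|w_Ru\|\le\|w_RDu\|+\epsilon\|w_Ru\|+C\|u\|\]
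with $C$ independent of $R$. Hence $e^{\epsilon\varrho}Du\in L^2$ implies $e^{\epsilon\varrho}u\in L^2$. Apply this first to $\eta$, for which $D\eta=0$, and then to $\xi$, for which $D\xi=\omega-\eta$.
\end{proof}

\subsection{Hodge theory}
Let $\overline\A$ be a smooth projective toroidal compactification with normal crossings boundary $\partial$. The Hodge bundle extends so that $\Omega^1(\log\partial)=\Sym^2\E$ \cite{FC}. Hence $\Omega^d(\log\partial)=\bigoplus\E_S$ on $\overline\A$.

\begin{thm}[Harris, Harris--Zucker]\label{HZ}\
\begin{enumerate}
\item The map $\Hh^k\to H^k(\A_g,\cc)$ has image the lowest weight part $W_kH^k$, and it respects the decomposition by bidegree \cite[Theorem 5.4 and Remark 5.5]{HZ}.
\item The Dolbeault complex of slowly increasing forms with values in $\E_S$ computes $H^*(\overline\A,\E_S)$. For $\eta\in\Hh^{p,q}$, the image of $[\eta]$ in $\Gr_F^pH^{p+q}=H^q(\overline\A,\Omega^p(\log\partial))$ is the Dolbeault class of $\eta$ \cite{Ha,HZ}.
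\end{enumerate}
\end{thm}

By part (1) and \eqref{PD}, the space $\Hh_c$ is graded by bidegree.

\section{The structure theorems of Vogan--Zuckerman and Arthur}\label{structure}

This section describes the representations in \eqref{mats} and the types of forms that they carry.

\subsection{Cohomological representations}
Let $x=(x_1\ge\dots\ge x_g)\in\rr^g$ act on $v_i$ with weight $x_i$ and on $\bar v_i$ with weight $-x_i$. Let $\fq=\fl\oplus\fu\subset\fg$, where $\fl$ is the zero weight space and $\fu$ is the sum of the positive weight spaces. Suppose $x$ has $a$ positive entries, $m$ zero entries and $b$ negative entries. The corresponding Levi subgroup is
\[L=\prod_j\U(a_j,b_j)\times\Sp_{2m}(\rr),\qquad\sum a_j=a,\quad\sum b_j=b,\]
with one unitary factor for each non-zero value of $|x_i|$. Let $e_\fq$ generate the top exterior power of $\fu\cap\fp$. It is a highest weight vector for $K$, of weight $\mu=2\rho(\fu\cap\fp)$.

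\begin{thm}[Vogan--Zuckerman \cite{VZ}, Salamanca-Riba \cite{SR}]\label{VZ}\
\begin{enumerate}
\item Every irreducible unitary $(\fg,K)$-module with non-zero cohomology is one of the modules $A_\fq$. The module determines $\fu\cap\fp$. The only $K$-type common to $A_\fq$ and $\wedge^*\fp$ is $\mu$, and it occurs once in $A_\fq$. Its highest weight vectors in $\wedge^*\fp$ are the vectors $e_\fq\wedge\nu$ with $\nu\in\wedge^*(\fl\cap\fp)^{L\cap K}$.
\item An irreducible unitary module with the infinitesimal character of a finite dimensional representation $\V$ is a module $A_\fq(\lambda)$. Here $\lambda$ is an extreme weight of $\V$, orthogonal to the roots of $\fl$ and non-negative on those of $\fu$. The highest weight of each $K$-type is $\lambda+2\rho(\fu\cap\fp)$ plus a sum of roots of $\fu\cap\fp$.
\end{enumerate}
\end{thm}

\begin{lem}\label{types}
Suppose $\pi_\infty=A_\fq$ contributes a non-zero form of type $(S,S')$ with $|S|=|S'|$.
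\begin{enumerate}
\item We have $\sigma_a(S)\ge am+\binom{a+1}2$ and $\sigma_b(S')\ge bm+\binom{b+1}2$.
\item If $a,b\le2$ and $\sigma_2(S),\sigma_2(S')\le2g-5$, then $L=\U(n,n)\times\Sp_{2g-4n}(\rr)$ with $n\le2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The $K$-type $\mu$ occurs in $V_S\otimes\overline{V_{S'}}$. Its highest weight vectors are divisible by $e_\fq$, and $e_\fq$ is divisible by $v_{\{m+a,\dots,m+1\}}$. The first inequality follows from \eqref{LR}, and the second is symmetric.

(2) The centre of $K$ lies in $L\cap K$, so each invariant $\nu$ is a sum of elements of bidegree $(j,j)$. Thus $|S|=|S'|$ gives $\dim\fu\cap\fp^+=\dim\fu\cap\fp^-$. If $a,b\le1$, this forces either $a=b=0$, or $a=b=1$ and $x_1=-x_g$.

Now suppose $a=2$; the case $b=2$ is symmetric. By (1), $2m+3\le2g-5$, so $b=2$. If $x_1+x_{g-1}>0$, then $e_\fq$ is divisible by $v_{\{g-1,g-3\}}$, which gives $\sigma_2(S)\ge2g-4$. Hence $x_1\le-x_{g-1}$, and symmetrically $-x_g\le x_2$. The chain $x_2\le x_1\le-x_{g-1}\le-x_g\le x_2$ shows that the unitary part of $L$ is $\U(2,2)$.
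\end{proof}

\subsection{Arthur parameters}
For a cuspidal representation $\tau$ of a general linear group, $\tau[d]$ denotes the isobaric sum of the $\tau|\det|^{c}$ for $c=\frac{d-1}2,\frac{d-3}{2},\dots,\frac{1-d}2$.

\begin{thm}[Arthur \cite{Ar}, Arancibia--M\oe glin--Renard \cite{AMR}]\label{Arthur}
Let $\pi$ be a discrete automorphic representation of $\Sp_{2g}$ of level one. There is a unique sum $\psi=\bigoplus\tau_i[d_i]$, with $\tau_i$ a self-dual cuspidal representation of $\GL_{n_i}$ of level one and $\sum n_id_i=2g+1$, which has the same Satake parameters and infinitesimal character as $\pi$.

If $\pi$ occurs in \eqref{mats}, then $n_id_i$ is odd for exactly one index $i=0$. Moreover $\pi_\infty\cong A_\fq$, where $L$ is the product of $\Sp_{d_0-1}(\rr)$ and, for each $i$, of $\lfloor n_i/2\rfloor$ unitary groups in $d_i$ variables.
\end{thm}

An account in our setting is given in the appendix to \cite{HT}. We write $\Hh_\psi$ for the part of \eqref{mats} with parameter $\psi$. These subspaces are the joint eigenspaces of the Hecke operators.

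\begin{lem}\label{param}
Suppose $\pi$ occurs in \eqref{mats} with $L=\U(n,n)\times\Sp_{2m}(\rr)$ and $n\ge1$. Then $\psi=f[2n]\oplus1[2m+1]$, where $f$ is generated by a cuspidal eigenform of weight $2g-2n+2$ for $\mathrm{SL}_2(\zz)$.
\end{lem}
\begin{proof}
The module $\pi_\infty$ determines $\fl\cap\fp$, hence the non-compact factors of $L$. So $d_0=2m+1$, and some $i\neq0$ has $d_i=2n$ and $n_i\ge2$. Since $2g+1=4n+2m+1$, we have $n_0=1$ and $n_i=2$, and there are no other terms. The infinitesimal character $(g,\dots,1)$ gives the weight.
\end{proof}

\section{Constant terms and compact supports}\label{boundary}

Throughout this section we fix
\[\psi=f[2n]\oplus1[2m+1],\qquad n\geq 1,\qquad g=2n+m\ge4n+2 .\]
Our goal is the following statement.

\begin{prop}\label{exact}
Let $\eta\in\Hh_\psi$ have type $(S,S')$ with $|S|=|S'|$. If
\[\sigma_{n+1}(S)<m+(m+1)+\dots+(m+n),\]
then $\star\eta$ is exact.
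\end{prop}

Let $e=v_{n+1}+\bar v_{n+1}$, and let $P=(\GL_1\times G')N$ be the stabilizer of the line through $e$. Here $G'=\Sp_{2g-2}$ acts on the other $g-1$ hyperbolic planes. We use primes for objects attached to $G'$. For an automorphic form $\varphi$, let $\varphi_N$ be its constant term along $N$, and let $\varphi^\flat$ be the restriction of $\varphi_N$ to $G'(\rr)$.

\subsection{Constant terms}
Let $\pi$ be a discrete representation of level one with parameter $\psi$, and fix a prime $p$. By Deligne's theorem, $f$ is tempered at $p$. Comparing Satake parameters, we see that $\pi_p$ is a subquotient of the normalized induction
\[J=\operatorname{Ind}_{\GL_{2n}\times\Sp_{2m}}^{G}\big((\chi\circ\det)\otimes1\big)\]
for a unitary character $\chi$ of $\qq_p^\times$. The first lemma is a case of the theory of singular forms \cite{Ho}. We include a proof.

\begin{lem}\label{nonzero}
The map $\varphi\mapsto\varphi_N$ is injective on $\pi$.
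\end{lem}
\begin{proof}
As $\pi$ is irreducible, it suffices to show that the map is non-zero. For a rational Lagrangian $\Lambda$, let $U_\Lambda\cong\Sym^2\Lambda$ be the unipotent radical of its stabilizer. The Fourier coefficients $\varphi_T$ along $U_\Lambda$ are indexed by rational symmetric forms $T$ on $\Lambda$.

Suppose $\varphi_T\ne0$. Then the corresponding twisted Jacquet module of $J$ is non-zero. Now $J$ consists of sections of a line bundle on the space of isotropic $2n$-planes $X\subset\qq_p^{2g}$, and unipotent stabilizers act trivially on the fibers. By the localization principle \cite{BZ1}, the character $T$ is trivial on the stabilizer in $U_\Lambda(\qq_p)$ of some $X$. This stabilizer contains $\Sym^2(\Lambda\cap X^\perp)$. So $T$ vanishes on a subspace of codimension at most $2n$, and has rank at most $4n\le g-2$.

Choose $\varphi$, $\Lambda$ and $T$ with $\varphi_T\ne0$ and the rank $k$ of $T$ maximal. The radical $R$ of $T$ has dimension at least $2$, and after conjugating by $G(\qq)$ we may assume $e\in R$. Then $N$, whose Lie algebra is $e\cdot e^\perp$, preserves $\Lambda$ and $T$.

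Take a rational vector $w\in e^\perp\smallsetminus R^\perp$. Put $\Lambda_0=\Lambda\cap w^\perp$ and $\Lambda_1=\Lambda_0\oplus\qq w$, so that $\Lambda_1$ is Lagrangian. Suppose $\varphi_T$ is not left invariant under $\exp(\ad\,ew)$. Then $\varphi$ has a non-zero Fourier coefficient along the subgroup $\Sym^2\Lambda_0\oplus\qq\, ew$ of $U_{\Lambda_1}$, for a character that is given by $T$ on the first summand and is non-trivial on the second. Expanding further along $U_{\Lambda_1}$, we find $T_1$ with
\[\varphi_{T_1}\ne0,\qquad T_1|_{\Lambda_0}=T|_{\Lambda_0},\qquad T_1(e,w)\ne0 .\]
Since $\Lambda_0+R=\Lambda$, the form $T|_{\Lambda_0}$ has rank $k$, and $e$ lies in its radical. Thus $T_1$ has rank $k+2$, a contradiction.

The vectors $w$ span $e^\perp$, because $\dim R\ge2$. Therefore $\varphi_T$ is left invariant under $N(\ad)$, and $(\varphi_N)_T=\varphi_T\ne0$.
\end{proof}

Let $t_1\gg\dots\gg t_{g-1}\gg1$ be the torus coordinates on a Siegel set of $G'$. We write $\delta$ for the modulus character of the Borel subgroup of $G'$, and put $y=t_1\cdots t_{g-1}$.

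\begin{lem}\label{growth}
Let $\varphi\in\pi$ have level one.
\begin{enumerate}
\item Left translation by $t\in\rr_{>0}\subset\GL_1(\rr)$ multiplies $\varphi_N$ by $t^{2n}$.
\item The automorphic form $\varphi^\flat$ has infinitesimal character $(g,\dots,m+1,m-1,\dots,1)$.
\item For every $\epsilon>0$, we have $|\varphi^\flat|^2\ll\delta\,y^{-1+\epsilon}$ on the Siegel set. In particular, $\varphi^\flat$ is square-integrable.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a standard parabolic subgroup with Levi factor $\prod\GL_{k_i}\times\Sp_{2g_0}$. Let $\bigotimes\tau_i|\det|^{c_i}\otimes\pi_0$ occur in the cuspidal part of the normalized constant term of $\varphi$, with $\tau_i$ unitary and $c_i$ real. Apply Theorem \ref{Arthur} to $\pi_0$ and compare Satake parameters. By the Jacquet--Shalika classification \cite{JS}, each $\tau_i|\det|^{c_i}$ is a constituent of $\psi$. So either $\tau_i=1$ and $c_i\in\zz$, or $\tau_i=f$ and $c_i\in\frac12+\zz$.

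Form the sequence in which each $c_i$ is repeated $k_i$ times. Since the $\tau_i$ are tempered at $p$, it is the beginning of the real part of an exponent in the Jacquet module of $J$ along the Borel subgroup. By the geometric lemma \cite{BZ2}, such a real part is a shuffle of $(-m,\dots,-1)$ with two initial segments, of total length $2n$, of
\[(-n+\tfrac12,\,-n+\tfrac32,\,\dots,\,n-\tfrac12).\]
Hence the integers among the $c_i$ are negative, and the first of them is $-m$. The half-integers occur in equal pairs, and each pair takes one term from each of the two segments. The successive pairs therefore have values $-n+\frac12,-n+\frac32,\dots$, and there are at most $n$ of them. We conclude that $c_i\le-\frac12$ for all $i$, and that $c_1=-m$ when $k_1=1$.

The infinitesimal character of $\pi$ is regular, so the centre of the enveloping algebra of $\GL_1\times G'$ acts semisimply on constant terms. Every non-zero automorphic form has a non-zero cuspidal component along some parabolic subgroup \cite[I.3.7]{MW}. Thus the only normalized exponent of $\GL_1$ on $\varphi_N$ is $-m$. This proves (2). As the modulus character of $P$ is $|t|^{2g}$ and $g-m=2n$, it also proves (1).

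For (3) we use \cite[Lemma I.4.1]{MW}. It bounds an automorphic form on a Siegel set, up to powers of logarithms, by $\delta^{1/2}$ times a sum over its cuspidal exponents. Each exponent may be altered by any weight in the span of the roots of its Levi subgroup. We use this freedom to assign the exponent $-\frac12$ to the coordinates of $\Sp_{2g_0}$. Then every $t_i$ has exponent at most $-\frac12$, and (3) follows.
\end{proof}

From now on, $\fq$ is defined by $x=(1^n,0^m,(-1)^n)$. Thus $L=\U(n,n)\times\Sp_{2m}(\rr)$, and
\[\mu=(M^n,0^m,(-M)^n),\qquad M=n+m+1 .\]

\begin{lem}\label{highest}
Suppose $\pi_\infty=A_\fq$. If $\varphi\in\pi$ is a non-zero highest weight vector of type $\mu$ and level one, then $\varphi^\flat\ne0$.
\end{lem}
\begin{proof}
Let $E$ be the span of the $K$-translates of $\varphi$. By Lemma \ref{nonzero}, Lemma \ref{growth}(1) and the Iwasawa decomposition, the $K'$-map $\flat$ is non-zero on $E$. By the branching rule, $E$ contains the $K'$-types
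\[\tau=(M^{n-1},i,0^{m-1},-j,(-M)^{n-1}),\qquad0\le i,j\le M,\]
each once. The one with $i=j=M$ is generated by $\varphi$. It suffices to show that $\flat$ kills the others.

By Lemma \ref{growth}, the image of $\flat$ lies in a unitary module to which Theorem \ref{VZ}(2) applies, with $\lambda$ conjugate to $(1^{2n},0^{m-1})$. Say $\lambda$ has $a$ entries $1$ and $b$ entries $-1$, where $a+b=2n$. The sum of the positive values taken by the non-compact roots of $G'$ on $\lambda$ is $a(a+m)+b(b+m)$. So every $K'$-type $\tau$ in the image satisfies
\[\sum_k|\tau_k|\ge\langle\tau,\lambda\rangle\ge2n+a(a+m)+b(b+m)\ge2nM .\]
This forces $i=j=M$.
\end{proof}

\subsection{The boundary form}
The Lie algebra of $N(\rr)$ is a Heisenberg algebra $\fn=W\oplus\rr e^2$, where $W=e\cdot\rr^{2g-2}$. Let $\V\subset\wedge^{2n}W_\cc$ be the primitive part. It is the representation of $G'$ with highest weight $(1^{2n},0^{m-1})$. We regard $W_\cc$ as a subspace of $\fg/\fk=\fp$.

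\begin{definition}
For $\eta\in\Hh^k_\psi$, the \emph{boundary form} $\beta(\eta)$ is the $(k-2n)$-form on $\A_{g-1}$, with values in the local system $\V^\vee$, given by
\[\beta(\eta)(u\otimes w)=\eta(w\wedge u)^\flat,\qquad u\in\wedge^{k-2n}\fp',\quad w\in\V .\]
\end{definition}

By Lemma \ref{growth}, the coefficients of $\beta(\eta)$ are square-integrable and have the infinitesimal character of $\V$. By Kuga's lemma \cite[Chapter II]{BW} and completeness, $\beta(\eta)$ is closed and coclosed.

\begin{lem}\label{eis}
If $\eta\in\Hh^k_\psi\cap\Hh_c$, then $\beta(\eta)=0$.
\end{lem}
\begin{proof}
Put $\beta=\beta(\eta)$ and $\Gamma_P=\Gamma\cap P$. We use the coordinates $\mathfrak H_g=N(\rr)\times\rr_{>0}\times\mathfrak H_{g-1}$. If $t$ is the middle coordinate, then $e$ has Hodge norm $t^{-1}$.

Each $w\in\V$ is primitive, hence a cycle in the homology complex of $\fn$. Contracting $w$ with a volume form therefore gives a closed invariant form on $N(\rr)$. In this way the closed $\V$-valued form $\star\beta$ defines a closed form $\alpha$ on $N(\rr)\times\mathfrak H_{g-1}$, invariant under $N(\rr)$ and $\Gamma_P$. Choose a smooth function $\theta(t)$ that vanishes for $t\le1$ and equals $1$ for $t\ge2$, and set
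\[\Theta=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\gamma^*(\theta(t)\alpha),\qquad\Psi=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\big|\gamma^*(d\theta\wedge\alpha)\big| .\]
At a point $z$, the number of non-zero terms is at most the number $C(z)$ of lattice vectors of Hodge norm at most $1$. So the sums are locally finite, $\Theta$ is a smooth form on $\A_g$, and $|d\Theta|\le\Psi$.

We claim that $e^{-\epsilon\varrho}\Psi\in L^2$ for every $\epsilon>0$. By Cauchy--Schwarz and unfolding,
\begin{equation}\label{unfold}
\int_{\A_g}e^{-2\epsilon\varrho}\Psi^2\ll\int_{\Gamma_P\backslash\mathfrak H_g,\ 1\le t\le2}e^{-2\epsilon\varrho}\,C\,|\beta|^2 .
\end{equation}
Over the Siegel set of $G'$, the lattice $\zz^{2g}$ has a basis whose Gram--Schmidt lengths are
\[t^{-1},\,t_1^{-1},\dots,t_{g-1}^{-1},\,t_{g-1},\dots,t_1,\,t .\]
Hence $C\ll y$ on the domain of integration. The lattice also has a rank $g$ sublattice of covolume at most $y^{-1}$. The logarithm of the least covolume of a rank $g$ sublattice is a Lipschitz function on $\A_g$, so $e^{-\varrho}\ll y^{-c}$ for some $c>0$. By Lemma \ref{growth}(3), the right side of \eqref{unfold} is at most a constant times $\int_{t_i\gg1}y^{-c\epsilon}\prod dt_i/t_i$, which is finite. This proves the claim.

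Now write $\eta=\omega-d\xi$ as in Lemma \ref{decay}. As $\omega$ is closed with compact support, $\int d\Theta\wedge\omega=0$. By the claim, $d\Theta\wedge\xi$ and its differential are integrable, so $\int d\Theta\wedge d\xi=0$ by Gaffney's form of Stokes' theorem \cite{Ga}. Thus $\int d\Theta\wedge\eta=0$.

On the other hand, $\Psi|\eta|$ is integrable, so we may unfold:
\[\int_{\A_g}d\Theta\wedge\eta=\int_{\Gamma_P\backslash\mathfrak H_g}d\theta\wedge\alpha\wedge\eta_N .\]
The element $t$ acts on $\V$ by $t^{2n}$. By Lemma \ref{growth}(1), the component of $\eta_N$ that pairs with $\alpha$ is therefore $\beta$ on every slice $t=\text{constant}$. So the integral is a non-zero multiple of $\|\beta\|^2$, and $\beta=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
Put $d=|S|$. The space $\Hh_c$ is Hecke stable and graded by bidegree. By \eqref{PD}, it suffices to show that every $\zeta\in\Hh_\psi^{d,d}\cap\Hh_c$ vanishes on $V_S\otimes\overline{V_{S'}}$.

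By Theorem \ref{Arthur}, the representations with parameter $\psi$ have Levi subgroups $\U(a,b)\times\Sp_{2m}(\rr)$ with $a+b=2n$. Only $a=b=n$ contributes in bidegree $(d,d)$, as only then does $\dim\fu\cap\fp^+$ equal $\dim\fu\cap\fp^-$. So $\zeta$ takes values in the $K$-type $\mu$ of a sum of copies of $A_\fq$. We must show that it vanishes on the highest weight vectors $e_\fq\wedge\nu$ lying in $V_S\otimes\overline{V_{S'}}$.

Let $V^{(m)}$ be the span of $v_{n+1},\dots,v_{n+m}$. For $Q\subset\{1,\dots,m\}$, let $\kappa_Q$ be the element of $V^{(m)}_Q\otimes\overline{V^{(m)}_Q}$ that corresponds to the identity map. There is an orthogonal decomposition
\[\wedge^*(\fl\cap\fp)^{L\cap K}=\bigoplus_QI\wedge\kappa_Q,\]
where $I$ is the algebra of invariants coming from $\U(n,n)$. We consider the two kinds of subsets $Q$.

\emph{Suppose $m\in Q$.} The vector $v_{\{m+n,\dots,m+1\}}$ is semi-invariant under $\GL(V^{(m)})$. By \eqref{vS}, its product with $V^{(m)}_Q$ lies in $V_{\{m+n,\dots,m+1\}\cup Q}$. By \eqref{LR} and the hypothesis on $\sigma_{n+1}(S)$, the space $e_\fq\wedge I\wedge\kappa_Q$ is orthogonal to $V_S\otimes\overline{V_{S'}}$. So the vectors $\nu$ that concern us lie in the sum of the other summands.

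\emph{Suppose $m\notin Q$.} Let $\kappa'_Q\in\wedge^*\fp'$ be the analogue of $\kappa_Q$ for the span of $v_{n+2},\dots,v_{n+m}$. It corresponds to a non-zero orthogonal projector on $V^{(m)}_Q$, so its average over $\U(m)$ is a non-zero multiple of $\kappa_Q$. Fix $\nu_0\in I$ and put
\[\varphi=\zeta(e_\fq\wedge\nu_0\wedge\kappa'_Q).\]
The argument of $\zeta$ has weight $\mu$. Its projection to the $\mu$-isotypic component is thus its projection to the space of highest weight vectors, which is obtained by averaging $\kappa'_Q$. Hence $\varphi$ is a non-zero multiple of $\zeta(e_\fq\wedge\nu_0\wedge\kappa_Q)$.

The root vectors of $\fu\cap\fp$ outside $\fp'$ are $v_{n+1}v_i$ for $i\le n$ and $\bar v_{n+1}\bar v_j$ for $j>n+m$. Modulo $\fk$ they equal $ev_i$ and $e\bar v_j$. These span an isotropic subspace of $W_\cc$, so their product $w$ lies in $\V$. Thus $\varphi=\zeta(w\wedge u)$ for some $u\in\wedge^*\fp'$, and Lemma \ref{eis} gives $\varphi^\flat=0$. If $\varphi$ were non-zero, it would generate a representation to which Lemma \ref{highest} applies. So $\varphi=0$, as required.
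\end{proof}

\section{Cycles and rank bounds}

We now measure the tangent spaces of a subvariety and combine the result with the previous two sections.

\subsection{A general criterion}
Let $Z\subset\A_g$ be an irreducible closed subvariety of dimension $d$ and codimension $c$.

\begin{definition}
For a smooth point $z\in Z$ and a $k$-dimensional subspace $U\subset\E_z$, consider the restriction map from $U\cdot\E_z\subset\Sym^2\E_z=T_z^*\A_g$ to $T_z^*Z$. Let $r_k(Z)$ be its maximal rank as $z$ and $U$ vary. A subset $S$ with $|S|=d$ is \emph{allowed} if $\sigma_k(S)\le r_k(Z)$ for all $k$.
\end{definition}

\begin{lem}\label{cycle}
The class $[Z]$ is represented by $\star\eta$, where $\eta\in\Hh^{d,d}$ is a sum of forms of types $(S,S')$ with $S$ and $S'$ allowed.
\end{lem}
\begin{proof}
The fiber of $\E_S$ at $z$ is spanned by the vectors \eqref{vS} formed from all bases of $\E_z$. Each of these is divisible by a product of $\sigma_k(S)$ elements of $U\cdot\E_z$, where $U$ is spanned by the first $k$ basis vectors. So if $S$ is not allowed, the forms in $\E_S$ restrict to zero on $Z$.

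Let $\widetilde Z$ resolve the closure of $Z$ in $\overline\A$. The image of $[Z]$ in $H^c(\overline\A,\Omega^c(\log\partial))$ is Serre dual to the restriction map
\[H^d(\overline\A,\Omega^d(\log\partial)(-\partial))\to H^d(\widetilde Z,\Omega^d)=\cc .\]
If $S$ is not allowed, this map kills the summand $H^d(\E_S(-\partial))$. Thus $[Z]$ has no component in $H^c(\E_{S^c})$.

For $\zeta\in\Hh^{c,c}$, let $\Pi_S\zeta$ be the sum of its components of type $(S^c,\,\cdot\,)$, and let $\overline\Pi_S\zeta$ be the sum of those of type $(\,\cdot\,,S^c)$. By Theorem \ref{HZ}, $\zeta$ is exact if and only if its Dolbeault class vanishes. So $\Pi_S$ preserves exactness, and by conjugation so does $\overline\Pi_S$. These commuting projectors therefore act on the $(c,c)$-part of $W_{2c}H^{2c}$, which contains $[Z]$. We have shown that $\Pi_S[Z]=0$ when $S$ is not allowed. As $[Z]$ is real, $\overline\Pi_S[Z]=0$ as well. The lemma follows.
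\end{proof}

Define
\[\Phi(k)=k\max(g-2k,0)+\frac{k(k+1)}2 .\]

\begin{thm}\label{criterion}
Let $g\ge6$, and suppose that
\begin{enumerate}
\item $r_k(Z)<\Phi(k)$ for $3\le k\le g$, and
\item either $r_2(Z)\le2g-6$, or $g\ge10$ and $r_2(Z)\le2g-5$.
\end{enumerate}
Then $[Z]\in RH^*(\A_g)$.
\end{thm}
\begin{proof}
Take $\eta$ as in Lemma \ref{cycle}, and decompose it by representations and types. Consider a non-zero component $\eta_1$ of type $(S,S')$ with $\pi_\infty=A_\fq$. If $k=\max(a,b)$, then $m\ge\max(g-2k,0)$. So Lemma \ref{types}(1) gives $r_k(Z)\ge\Phi(k)$, and hypothesis (1) gives $k\le2$. By Lemma \ref{types}(2), we have $L=\U(n,n)\times\Sp_{2m}(\rr)$ with $n\le2$. When $n\geq 1$, Lemma \ref{param} gives the parameter.

If $n=1$, then $g\ge4n+2$ and $\sigma_2(S)<2g-3=m+(m+1)$. So $\star\eta_1$ is exact by Proposition \ref{exact}.

If $n=2$, then $r_2(Z)\ge\Phi(2)=2g-5$, so $g\ge10=4n+2$. Moreover,
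\[\sigma_3(S)<\Phi(3)=3g-12<m+(m+1)+(m+2).\]
Again $\star\eta_1$ is exact.

Only the components with $n=0$ remain, and these are invariant forms. So $[Z]$ lies in $RH^*(\A_g)\otimes\cc$. Being rational, it lies in $RH^*(\A_g)$.
\end{proof}

\subsection{Verifying the bounds}
The following inequality covers all three applications.

\begin{lem}\label{numerics}
Let $h\ge1$ be an integer with $4h+2<g$. If
\begin{equation}\label{hbound}
r_k(Z)\le g\sum_{j=0}^{k-1}\max(1-j/h,0)\quad\text{for all $k$,}
\end{equation}
then $Z$ satisfies the hypotheses of Theorem \ref{criterion}.
\end{lem}
\begin{proof}
We have $r_2(Z)\le2g-g/h<2g-4$. If $g<10$, then $h=1$ and $r_2(Z)\le g\le2g-6$. This gives (2).

On the real interval $[0,g/2]$, the function $\Phi(k)=kg-k(3k-1)/2$ is concave. Beyond that interval, $\Phi$ is increasing. For $3\le k\le h+1$,
\[r_k(Z)\le kg-\frac gh\binom k2<kg-2k(k-1)\le\Phi(k).\]
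For $k\ge k_0:=\max(3,h+1)$, we use the bound $r_k(Z)\le g(h+1)/2$. It is enough to compare this with $\Phi(k_0)$ and $\Phi(g/2)$. If $h=1$, then $\Phi(k_0)=3g-12>g$. If $h\ge2$, then $\Phi(k_0)\ge(h+1)(g-2h)>g(h+1)/2$. Finally, $\Phi(g/2)=g(g+2)/8$ exceeds $g(h+1)/2$ exactly when $4h+2<g$.
\end{proof}

We also need to identify the classes we obtain. The projection $\taut$ is defined by pairing with multiples of $\lambda_g$ on $\overline\A$, and $\lambda_g$ vanishes on $\partial$ \cite{CMOP}. A cohomology class on $\overline\A$ that vanishes on $\A_g$ is pushed forward from the components of $\partial$. So $\taut$ depends only on the class of a cycle in $H^*(\A_g,\qq)$. In particular, a cycle whose class lies in $RH^*(\A_g)$ is homologous to its projection.

\begin{proof}[Proof of Theorem \ref{main}]
The product map is finite, so it suffices to treat the image $Z$ of an irreducible subvariety. At a general point $z$, we have $\E_z=\bigoplus E_i$ with $\dim E_i=g_i$, and restriction to $T_z^*Z$ factors through $\bigoplus\Sym^2E_i$. The image of $U\cdot\E_z$ there lies in $\bigoplus U_i\cdot E_i$, where $U_i$ is the projection of $U$ to $E_i$. As $\dim U_i\le k$,
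\begin{equation}\label{prodbound}
r_k(Z)\le\sum_i\sum_{j=0}^{k-1}\max(g_i-j,0).
\end{equation}
With $h=\max g_i$, we have $g_i-j\le g_i(1-j/h)$, and \eqref{hbound} follows. Now apply Lemma \ref{numerics} and Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{socle}]
Let $Z$ be irreducible of codimension at least $\binom g2$. Then $r_k(Z)\le\dim Z\le g$ for all $k$. For $g\ge7$, apply Lemma \ref{numerics} with $h=1$. For $g\le5$, the statement is \cite[Proposition 7]{COP}.

Let $g=6$. Hypothesis (2) of Theorem \ref{criterion} holds, and hypothesis (1) was needed only to exclude $\max(a,b)\ge3$. By Lemma \ref{types}(1), that case requires $a=b=3$. Since $\dim\fu\cap\fp^\pm\le\dim Z\le6$, we then have $x_i+x_j=0$ for $i\le3<j$, so $L=\U(3,3)$. Lemma \ref{param} would give a non-zero cusp form of weight $8$ for $\mathrm{SL}_2(\zz)$, and there is none. So the proof of Theorem \ref{criterion} applies.

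The displayed formula is the value of $\taut([\A_1\times\dots\times\A_1])$ from \cite[Theorem 6]{CMOP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RM}]
Let $h=g/[F:\qq]$. We may assume that $Z$ is irreducible. It then lies in one of the countably many Hilbert--Siegel subvarieties attached to $F$. At a general point, $\E_z$ is the sum of the $h$-dimensional eigenspaces $E_i$ of $F$, and restriction to $T_z^*Z$ factors through $\bigoplus\Sym^2E_i$. If $h=1$, then $\dim Z\le g$ and Theorem \ref{socle} applies. Otherwise our assumptions give $4h+2<g$, and we conclude from \eqref{prodbound} as before.
\end{proof}

The criterion also covers some products with one larger factor.

\begin{example}
Consider $\A_1^{g-h}\times\A_h$ with $h\ge2$ and $g\ge2h+4$. Here \eqref{prodbound} gives $r_2\le g+h-1\le2g-6$. For $3\le k\le h+1$, it gives
\[\Phi(k)-r_k\ge(k-1)(g-h)-k^2>0 .\]
For $k\ge h+1$, the bound is the constant $g+\binom h2$, which is less than both $\Phi(h+1)$ and $\Phi(g/2)$. By Theorem \ref{criterion} and \cite[Theorem 6]{CMOP},
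\[[\A_1^{g-h}\times\A_h]=\Big(\prod_{i=h+1}^g\frac i{6|B_{2i}|}\Big)\lambda_h\cdots\lambda_{g-1}\quad\text{in }H^*(\A_g,\qq).\]
\end{example}

\section{Conclusion and remaining questions}

For almost all partitions of $g$, the determinantal formula of \cite{CMOP} computes the cohomology class of the product locus itself. Any non-tautological part of these cycles in the Chow ring is homologically trivial. Our method does not show that this part vanishes, so we do not settle the Question or the Conjecture in the Chow ring.

In cohomology, the partitions not covered here all have a part of size at least $(g-2)/4$. By (c), some of them give non-tautological classes. Once hypothesis (1) of Theorem \ref{criterion} fails, representations with larger unitary factors $\U(n,n)$ can carry forms of allowed type. Deciding whether these contribute appears to require computing their periods over the product locus. We do not know whether the constant $1/4$ in Theorem \ref{main} is optimal.

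\end{document}
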